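\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\proof}{\par\noindent{\bf Proof\/: }}
\newcommand{\QED}{\quad\rule{4pt}{8pt}\par\medskip}
\newcommand{\In}{{\sf in}}
\newcommand{\Out}{{\sf out}}
\newcommand{\Swap}{{\sf swap}}
\newcommand{\Switch}{{\sf switch}}
\newcommand{\far}{{\it far}}
\newcommand{\near}{{\it near}}

\title{Growth of Groups of Fractions:\\ a question of Grigorchuk answered}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A finitely generated cancellative semigroup of subexponential growth is
constructed whose group of fractions has exponential growth.
This answers a question of R. Grigorchuk.
The growth of the semigroup is at most $\exp(Cn^{\beta})$ with $\beta<1$,
and two generators suffice.
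The construction has a parallel in generalized qualitative probability, in which
a common part cannot always be cancelled when what remains is negligible.
\end{abstract}

\section{INTRODUCTION}
In~\cite{Gr88}, Grigorchuk extended Gromov's theorem to semigroups: a finitely
generated cancellative semigroup has polynomial growth iff it has a virtually
nilpotent group of fractions.
Polynomial growth therefore survives the adjunction of inverses.
A cancellative semigroup of subexponential growth also has a group of
fractions, and Grigorchuk asked whether that group can have exponential growth.
This is Problem (G6) of~\cite{BMS}, and we know of no earlier answer.
The closest counterexample known to us concerns identities: Ivanov and
Storozhev~\cite{IS} found a semigroup that satisfies a non-trivial identity and
whose group of fractions contains a non-cyclic free group.

In this paper, the question is answered.
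We exhibit five permutations that generate a monoid of growth at most
$\exp(Cn^{\beta})$, where $\beta=1-1/1750$, and a group of exponential growth.
Four of them are involutions, so a single inverse makes the whole difference.
The group even contains a non-empty paradoxical set.

Three earlier ideas are related to the construction.
\begin{itemize}
\item
Lehmann~\cite{Le} splits Savage's additivity condition into its two directions.
A common part may always be added to both sides of a comparison.
Its removal is guaranteed only when what remains is not negligible with respect
to it.
Events then fall into ranks, and an event that is negligible in the whole may
be decisive within its own rank.
A similar pattern appears for words.
Lemma~\ref{le:negl} shows where a counterexample must be sought.
Our letters are divided into ranks, each used rarely in comparison with the
previous one, and each indispensable.
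Every positive rank has two letters whose difference is drowned by their common
part unless that part is cancelled.
\item
Bartholdi and Erschler showed that inverted orbits of Grigorchuk's group grow
sublinearly~\cite{BE12}.
They also showed how to pack infinitely many generators into a single one, by
letting them act at distant points of an orbit~\cite{BE14}.
Both devices are used here, and the versions we need are proved below.
\item
The shifts of a maximal shift-register sequence are nearly
uncorrelated~\cite{Go}.
We use the underlying orthogonality of characters to make the drowning
quantitative.
\end{itemize}

\section{FRACTIONS AND NEGLIGIBILITY}
Permutations act on the right, and $C$ stands for various absolute constants.
Let $S$ be the monoid and $\Gamma$ the group generated by a finite set of
permutations.
Being contained in a group, $S$ is cancellative.
A word is {\em positive} if it uses no inverses.
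Let $\gamma_S(n)$ count the elements given by positive words of length at most
$n$, and $\gamma_\Gamma(n)$ those given by arbitrary words of length at most
$n$.
Both functions are submultiplicative, so $\lim n^{-1}\log\gamma(n)$ exists.
Growth is {\em subexponential} if this limit is zero, and {\em exponential}
otherwise.
Our first lemma is classical.
\begin{lemma}
\label{le:Ore}
If $S$ has subexponential growth, then $\Gamma=SS^{-1}=S^{-1}S$, i.e.,
$\Gamma$ is the group of fractions of $S$.
\end{lemma}
\proof
If $sS\cap s'S=\emptyset$, then $s$ and $s'$ generate a free monoid, which is
excluded.
Hence $S^{-1}S\subseteq SS^{-1}$, and $SS^{-1}$ is a group.
The other equality is symmetric.
\QED
In this situation any finite set of fractions has a common denominator.
Let $\delta(n)$ be the least $m$ for which there is $e\in S$ such that $ge$ is
given by a positive word of length at most $m$, for every $g\in\Gamma$ of length
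at most $n$.
The denominator can be cancelled from a growth estimate unless the fractions
are negligible beside it.
\begin{lemma}
\label{le:negl}
If $S$ has subexponential growth, then either $\Gamma$ has subexponential
growth or $n/\delta(n)\to0$.
\end{lemma}
\proof
We have $\gamma_\Gamma(n)\le\gamma_S(\delta(n))$.
If $\delta(n)/n$ is bounded along a subsequence, then
$n^{-1}\log\gamma_\Gamma(n)$ tends to zero along it.
\QED
We must therefore arrange that the imitation of inverses by positive words
becomes more and more expensive as the scale increases.

\section{GRIGORCHUK'S GROUP}
Let $\Omega$ be the set of infinite binary sequences.
The group $G$ of~\cite{Gr84} is generated by four involutions of $\Omega$.
The first, $a$, changes the first digit, and
\[
\begin{array}{lll}
(0\xi)b=0(\xi a), & (0\xi)c=0(\xi a), & (0\xi)d=0\xi,\\
(1\xi)b=1(\xi c), & (1\xi)c=1(\xi d), & (1\xi)d=1(\xi b).
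\end{array}
\]
The set $K=\{1,b,c,d\}$ is a group.
Its elements can change only the digit that follows the first $0$, and two of
them do change it.
We use one published estimate~\cite{Ba}:
\begin{equation}
\label{eq:G}
\gamma_G(n)\le\exp(Cn^{0.77}).
\end{equation}

The group $G$ acts also on strings of length $k$.
Let $Y_k$ be the graph on these strings in which two distinct strings are
adjacent if a generator exchanges them.
\begin{lemma}
\label{le:path}
\begin{enumerate}
\item $Y_k$ is a path with ends $1^k$ and $1^{k-1}0$.
For $k\ge2$, the string $0^k$ is at distance at least $2^{k-2}$ from both ends.
\item If the first $k$ digits of $\xi\in\Omega$ do not form an end of $Y_k$, no
generator changes a later digit of $\xi$.
\item There are distinct $\xi_0,\xi_1,\ldots\in\Omega$, each obtained from its
predecessor by a generator, with the following property.
For all $k$ and $i$, every string of length $k$ is a prefix of some $\xi_n$
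with $i2^k\le n<(i+1)2^k$.
\end{enumerate}
\end{lemma}
\proof
For $k\ge2$, $Y_k$ consists of two copies of $Y_{k-1}$, distinguished by the
last digit, and of one edge joining $1^{k-2}01$ to $1^{k-2}00$.
By induction it is a path with the stated ends.
Its four quarters consist of the strings ending in $11$, $01$, $00$ and $10$,
in this order.
This proves part~1.
In part~2, the first $0$ occurs before position $k$.
For part~3, append $111\ldots$ to the vertices of $Y_k$, listed from $1^k$.
Each of these lists begins the next one, and their union is a succession of
copies of $Y_k$, for every $k$.
\QED
Given a word and a point $\xi$, a {\em visitor} of $\xi$ is a point sent to
$\xi$ by some prefix of the word, possibly empty.
The visitors form what is called an inverted orbit in~\cite{BE12}.
We need a bound that is uniform in $\xi$, and obtain it by Grigorchuk's
contraction argument.
Put $\alpha=\log8/\log12$, so that $\alpha<6/7$.
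\begin{lemma}
\label{le:visit}
Under a word of length at most $n$ in $a,b,c,d$, where $n\ge1$, every point of
$\Omega$ or of $Y_k$ has at most $96n^{\alpha}$ visitors.
\end{lemma}
\proof
Visitors of a string lift to visitors of any sequence extending it, so it is
enough to consider $\Omega$.
We bound the number of points that visit $F(\xi)=\{\xi,\xi a\}K$.
This set has at most four points.
It is $K$-invariant, so we may multiply out consecutive letters of $K$ and write
the word as $\kappa_0a\kappa_1\cdots a\kappa_m$, with {\em syllables}
$\kappa_l\in K$.
The number of visitors is then at most $4(m+1)$.

The word has two {\em children}: the words that act on the remainder of a
sequence beginning with $0$ and with $1$, respectively.
Let $\sigma$ be the automorphism $b\mapsto c\mapsto d\mapsto b$ of $K$.
Each $\kappa_l$ contributes $\sigma(\kappa_l)$ to one child.
To the other it contributes $a$ if $\kappa_l\in\{b,c\}$, and nothing otherwise.
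Let $\xi'$ be $\xi$ without its first digit.
Deletion of the first digit maps $F(\xi)$ into $F(\xi')$.
The number of visitors of $F(\xi)$ is therefore at most the sum, over the two
children, of the numbers of visitors of $F(\xi')$.

Let $m_i$ be the total number of letters $a$ in the $2^i$ words of generation
$i$.
Then $m_{i+1}$ is the number of syllables of generation $i$ that lie in
$\{b,c\}$, so $m_{i+1}\le m_i+2^i$.
The syllables of generation $i$ are products of disjoint families of the
elements $\sigma^i(\kappa_l)$.
Since $\{1,d\}$ is a subgroup, $m_{i+1}$ is at most the number of $l$ with
$\sigma^i(\kappa_l)\in\{b,c\}$.
Each $l$ is counted for at most two of $i=0,1,2$.
Hence $m_1+m_2+m_3\le2(m+1)$, and $m_3\le2m/3+7$.
Iteration gives $m_{3r}\le(2/3)^rn+8^r$.
For the least $r\ge0$ with $12^r\ge n$, the number of visitors is at most
$4(m_{3r}+8^r)\le12\cdot8^r\le96n^\alpha$.
\QED
Our next lemma says that points can be carried along $Y_k$ only at a low rate,
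and that one particular word attains the best rate up to a constant.
Call the ends of $Y_k$ $\far$ and $\near$.
\begin{definition}
\label{def:cross}
A {\em crossing} of a word $u_1\cdots u_n$ is a pair $s<s'$ such that
$u_{s+1}\cdots u_{s'}$ takes $\far$ to $\near$, and none of its non-empty proper
prefixes takes $\far$ to an end.
\end{definition}
A crossing is determined by its start $s$, and also by its finish $s'$.
A {\em run} of a word is a maximal subword in the letter $a$ alone, or in the
letters $b,c,d$ alone.
\begin{lemma}
\label{le:cross}
Let $y=2^k\ge4$.
Let $u$ be a shortest word with at least $y$ crossings of $Y_k$, and write its
length as $\lambda y$.
\begin{enumerate}
\item $u$ has exactly $y$ crossings, and $y^{1/7}/384\le\lambda\le2y$.
\item A word with $\nu$ runs has at most $2y+16\nu/\lambda$ crossings.
\end{enumerate}
\end{lemma}
\proof
Moving one point back and forth $y$ times shows that $u$ exists and that
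$\lambda\le2y$.
Each letter finishes at most one crossing, so $u$ has exactly $y$ of them.
A crossing takes at least $y-1$ letters.
Cut $u$ into at most $4\lambda$ pieces of length at most $y-2$.
The crossings that finish in one piece are made by distinct points, all of which
visit $\near$ during that piece.
By Lemma~\ref{le:visit}, $y\le4\lambda\cdot96y^{6/7}$, which proves part~1.

During a run, a point stays on one edge, and so meets at most one end.
Whether it does depends only on the set of partial products of the run.
We may replace each run by a word of length at most four, with the same product
and the same set of partial products, without changing the number of crossings.
Cut the resulting word into at most $1+8\nu/(\lambda y)$ pieces shorter than
$u$.
Each piece contains fewer than $y$ crossings.
Each cut is straddled by at most $y$ crossings, one for each point of $Y_k$.
This proves part~2.
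\QED

\section{A RANKED FAMILY OF PERMUTATIONS}
We shall define disjoint finite sets $V_0,V_1,\ldots$, with union $V$, and a few
permutations of $V$ for each $j$, called the {\em letters of rank $j$}.
A letter fixes every point not mentioned in its definition.
Put
\[
k_j=10\cdot2^j,\qquad x_j=2^{k_j},\qquad t_0=2,\qquad t_j=x_j^{120}\quad(j\ge1).
\]
Thus $x_{j+1}=x_j^2$.

Fix $j\ge1$, write $x=x_j$ and $t=t_j$, and put
\[
D=x^8,\qquad y=x^{50},\qquad w=x^{70},\qquad\mbox{so that } t=wy.
\]
Let $Y$ be the path $Y_k$ that has $y$ vertices, and let $u$ and $\lambda$ be
given by Lemma~\ref{le:cross}.
Then $x^6<\lambda\le2x^{50}$.
Let $q$ be the power of two with $\lambda x^2\le q<2\lambda x^2$, and let
$A=w/q$.
Notice that $q>D$ and that $A$ is an integer with $A\ge4D$.

In the field $\mathbb F_q$, choose a generator $\theta$ of the multiplicative
group and a non-trivial additive character $\chi$.
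The values of $\chi$ are $\pm1$.
A {\em block} is an element $(z,h)$ of
$B=\mathbb F_q\times\mathbb Z/4A\mathbb Z$, and $h$ is its {\em height}.
Let $B_1$ be the set of blocks with height in $[0,A)$, and $B_2$ the set of
those with height in $[2A,3A)$.
Each has $w$ elements.
Define
\[
V_j=(B\times Y)\cup O_j\cup T_j,
\]
where $O_j$ and $T_j$ are two further sets, of $t$ points each.
Let $V_0$ have two points.
Then $|V_0\cup\cdots\cup V_j|\le7t$.

The first two letters of rank $j$ act on $B\times Y$.
\[
{\bf (L1)}\quad (z,h,\eta)p=(\theta z,\,h+\chi(z),\,\eta),\qquad
(z,h,\eta)p'=(\theta z,\,h,\,\eta).
\]
Their common part is the multiplication by $\theta$.
In $pp'^{-1}$ it is cancelled, and repetition of this word moves each height
steadily in one direction.
In particular,
\begin{equation}
\label{eq:U}
U=(pp'^{-1})^{2A}
\end{equation}
adds $2A$ to every height and does nothing else.
In a positive word the multiplication cannot be cancelled, and the direction
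keeps changing.

The next four letters move points along $Y$.
A block must alternate between $B_1$ and $B_2$ for its points to get far.
\begin{description}
\item[(L2)] $\tilde a$ acts as $a$ on the last coordinate of $B_1\times Y$.
The letters $\tilde b,\tilde c,\tilde d$ act as $b,c,d$ on the last coordinate
of $B_2\times Y$.
\end{description}
The last three letters connect the ranks.
Divide $T_{j+1}$ and $O_j$ into numbered {\em slices} of $w$ points.
\begin{description}
\item[(L3)] $\In$ maps the first slice of $T_{j+1}$ onto $B_1\times\{\far\}$,
each other slice onto the preceding one, and $B_1\times\{\far\}$ onto the last
slice.
\item[(L4)] $\Out$ maps $B_1\times\{\near\}$ onto the first slice of $O_j$,
each slice but the last onto the following one, and the last slice onto
$B_1\times\{\near\}$.
\item[(L5)] $\Swap$ exchanges $O_j$ and $T_j$.
\end{description}
The bijections used in (L3)--(L5) are arbitrary.
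Rank $0$ has only two letters.
One is $\Switch$, the transposition of $V_0$.
The other is $\In$, defined as in (L3) with $V_0$ in place of
$B_1\times\{\far\}$ and with $T_1$ divided into slices of two points.

We may now pack all these letters into one.
Give the letters of rank $j$ distinct {\em addresses}, each consisting of
$0^{k_j}1$ followed by four digits.
No address is a prefix of another.
\begin{definition}
\label{def:main}
Let $G$ act on $\Omega\times V$ through the first coordinate.
Let $(\xi,v)f=(\xi,vs)$ if $\xi$ begins with the address of a letter $s$, and
$(\xi,v)f=(\xi,v)$ if it begins with no address.
From here on, $S$ is the monoid and $\Gamma$ the group generated by
$a,b,c,d,f$.
\end{definition}

\section{PROPERTIES OF THE GROUP}
With inverses available, new points can be brought to $V_0$ at a constant pace.
Each pair that arrives can record one bit.
\begin{lemma}
\label{le:tree}
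There are a constant $R$ and distinct elements $g_\epsilon\in\Gamma$, indexed by
the finite binary strings $\epsilon$, such that $g_\emptyset=1$ and
$g_\epsilon^{-1}g_{\epsilon i}$ has length at most $R$ for $i=0,1$.
\end{lemma}
\proof
Let the first coordinate follow the path $\xi_0,\xi_1,\ldots$ of
Lemma~\ref{le:path}, being at $\xi_n$ at time $n$.
For each $j$, divide time into consecutive {\em slots} of length $32x_j$, and
into consecutive {\em periods} of length $P_j=32x_1t_j$.
All these lengths are powers of two.
During a slot of rank $j$, the path meets every address of rank $j$.
By inserting $f$ or $f^{-1}$ at the right time, we may therefore apply to $V$
any one letter of rank $j$, or its inverse, in each slot.
Different ranks never compete for the same time.

We now fix a schedule.
In the second half of each period of rank $0$, apply $\In$, and reserve a later
slot for an optional $\Switch$.
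In each period of rank $j\ge1$, apply $\Swap$ in the first slot.
In its second half, apply the word obtained from $u$ as follows.
\begin{itemize}
\item Insert $\In$ at the start of each crossing and $\Out$ at its finish.
\item Replace $a$ by $\tilde a$, and replace $b,c,d$ by
$U\tilde bU$, $U\tilde cU$, $U\tilde dU$.
\end{itemize}
This word has at most $\lambda y(8A+1)+2y\le11t_j/x_j^2$ letters, and the half
period has more than $t_j/x_j$ slots, so there is room.
Since $32x_{j+1}\le P_j/2$ for all $j\ge0$, each $\Swap$ of rank $j+1$ falls in
the first half of a period of rank $j$.

Run the schedule without switches, with a token placed initially on each point
of $V$.
Call a token {\em new} as long as it has not been in $V_0$.
We make two observations.

First, between successive swaps of rank $j+1$, the letter $\In$ of rank $j$ is
applied exactly as many times as $T_{j+1}$ has slices.
For $j\ge1$ this number is $yt_{j+1}/t_j=t_{j+1}/w$, and for $j=0$ it is
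$t_1/2$.
It is not applied before the first such swap.
Each application therefore brings in tokens that have been in $T_{j+1}$ since
the latest swap of rank $j+1$.

Second, let $j\ge1$.
By~(\ref{eq:U}), the words substituted for $a,b,c,d$ act on $B_1\times Y$ as
$a,b,c,d$ act on $Y$.
The tokens brought in at the start of a crossing avoid both ends until its
finish, so the intervening letters $\In$ and $\Out$ do not disturb them.
At the finish they are moved to $O_j$.
Since $O_j$ has $y$ slices, at the end of the period it holds exactly the tokens
of the $y$ crossings.

It follows, by induction on time, that immediately after any swap of rank $j$
all tokens in $T_j$ are new.
For the first swap of that rank, they are the untouched initial contents of
$O_j$.
For a later one, they were in $T_{j+1}$ immediately after an earlier swap of
rank $j+1$, and have since stayed in $T_{j+1}\cup V_j$.
By the first observation, each $\In$ of rank $0$ then brings two new tokens to
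$V_0$.

For $\epsilon\in\{0,1\}^n$, let $g_\epsilon$ be the element given by the first
$n$ periods of rank $0$, the $i$-th optional switch being applied iff
$\epsilon_i=1$.
Each such period contributes at most $R=2P_0$ generators or inverses.
We have
\[
(\xi_0,v)g_\epsilon=
(\xi_{nP_0},\ v\,\tau_1^{\epsilon_1}\cdots\tau_n^{\epsilon_n}\pi_n).
\]
Here $\pi_n$ is the permutation obtained without switches, and $\tau_i$
transposes the initial positions of the $i$-th pair of new tokens.
The $\tau_i$ have disjoint supports and the points $\xi_{nP_0}$ are distinct.
Hence $g_\epsilon$ determines $n$ and $\epsilon$.
\QED

\section{PROPERTIES OF THE SEMIGROUP}
To count positive words, we cut $V$ at a suitable rank $j\ge1$.
We keep the notation $x,y,w,t,q,A,D,\lambda$ for that rank.
The ranks from $j$ on produce few permutations, because their addresses are far
apart.
Let $f_j$ be defined like $f$, with all letters of rank less than $j$ replaced
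by the identity, and let $\rho=x/4$.
\begin{lemma}
\label{le:local}
Positive words of length at most $\rho$ in $a,b,c,d,f_j$ give at most
$\exp(C\rho^{6/7})$ permutations of $\Omega\times V$.
\end{lemma}
\proof
Write $k=k_j$.
Every address used by $f_j$ begins with $0^k$.
For $e\in Y_k$, let $m(e)$ be the number of occurrences of $f_j$ at which the
image of $e$ is $0^k$.
If $m(e)=0$, the word acts on points with prefix $e$ as does its image in $G$.
If $m(e)>0$, the trajectory of $e$ stays at distance less than $\rho=2^{k-2}$
from $0^k$.
By Lemma~\ref{le:path}, no later digit is then changed.
So, for a point $(e\xi,v)$, the same permutation is applied to $v$ exactly
$m(e)$ times, namely the one that $f_j$ applies at $0^k\xi$.

The permutation is thus determined by the image of the word in $G$ and by the
function $m$.
By Lemma~\ref{le:visit}, $m$ is non-zero on at most $96\rho^\alpha$ of the
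$4\rho$ strings.
There are at most $(4\rho^2+1)^{96\rho^\alpha}$ such functions.
We conclude by~(\ref{eq:G}) and $\alpha<6/7$.
\QED
The lower ranks may act in a complicated way, but we shall see that few points
reach them.
Fix a positive word of length $n\ge x^{125}$ in $a,b,c,d,f$.
For each starting point $\xi\in\Omega$, it applies a sequence of letters to $V$,
at most one at each step.
The letters of rank at most $j$ in this sequence, and their times, depend only
on the first $k_j+5$ digits of $\xi$.
We call these digits the {\em class} of $\xi$; there are $32x$ classes.
Put
\[
\begin{array}{l}
Z=(V_0\cup\cdots\cup V_j)-(B\times\{\far\}),\\[2pt]
N=V_0\cup\cdots\cup V_{j-1}\cup O_j\cup T_j\cup(B\times\{\near\}).
\end{array}
\]
\begin{definition}
\label{def:exc}
An {\em excursion} is a maximal segment of the trajectory of a point of $V$
that stays in $Z$, provided this segment meets $N$.
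\end{definition}
Letters of rank greater than $j$ fix $Z$ pointwise.
The set of excursions therefore depends only on the class of $\xi$.
A point enters or leaves $Z$ only through $B\times\{\far\}$, and it needs at
least $y-1$ steps to pass between that set and $N$.
The next lemma is the place where positivity is essential.
\begin{lemma}
\label{le:exc}
Each class has at most $528\,n/x^2$ excursions.
\end{lemma}
\proof
Fix the class, and follow each block as it is moved by $p$ and $p'$.
The letters (L2) that act while it is in the appropriate set $B_1$ or $B_2$ form
a word in $a,b,c,d$: the word of that block.
At most $7t$ excursions start at time $0$.
Any other excursion begins with a crossing of the word of some block, and this
block and crossing determine the excursion.
We must count these crossings.

Cut time into at most $2n/D$ windows of length at most $D$, and lift heights to
the integers.
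In a given window, the block that starts at $(z,h)$ changes its height by
\[
\Delta=\sum_{i\in I}\chi(\theta^iz),\qquad I\subseteq\{0,\ldots,D-1\},
\]
where $I$ does not depend on the block.
No exponent is repeated, since each occurrence of $p$ or $p'$ multiplies $z$ by
$\theta$ and no inverse occurs.
As $D<q$, the characters $z\mapsto\chi(\theta^iz)$ are distinct, hence
orthogonal.
The mean of $\Delta^2$ over the blocks is therefore at most $D$, and the mean of
$|\Delta|$ at most $x^4$.

Between two successive runs of its word, a block passes from one of $B_1$, $B_2$
to the other, so its height changes by at least $A$.
The windows wholly contained in this passage contribute at least
$A-2D\ge A/2$ to the sum of its values $|\Delta|$.
Its number $\nu$ of runs is thus at most $1+(2/A)\sum|\Delta|$, the sum being
over all windows.
Adding over the $4qA=4w$ blocks, we obtain
\[
\sum\nu\le4w+4qA\cdot\frac2A\cdot\frac{2n}{D}\cdot x^4=4w+\frac{16qn}{x^4}.
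\]
By Lemma~\ref{le:cross} and $q<2\lambda x^2$, the total number of crossings is
at most
\[
8wy+\frac{16}{\lambda}\Bigl(4w+\frac{16qn}{x^4}\Bigr)\le9t+\frac{512\,n}{x^2}.
\]
Finally, $t\le n/x^2$.
\QED
We may now put the pieces together.
\begin{theorem}
\label{the:main}
The cancellative monoid $S$ satisfies $\gamma_S(n)\le\exp(Cn^\beta)$, where
$\beta=1-1/1750$.
Its group of fractions is $\Gamma$, and $\Gamma$ has exponential growth.
\end{theorem}
\proof
For large $n$, choose $j\ge1$ such that $x=x_j$ satisfies
$x^{125}\le n<x^{250}$.
Fix {\em cuts}, including the times $0$ and $n$, that divide $[0,n]$ into at
most $2n/\rho$ pieces of length at most $\rho$.
Given a positive word of length $n$, record the following.
\begin{enumerate}
\item For each piece, the permutation it gives when $f$ is replaced by $f_j$.
\item For each class and each excursion that contains a whole piece: the class,
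the first and last cuts in the excursion, and its positions in $V$ at these two
cuts.
\end{enumerate}

We claim that these data determine the element of $S$.
Follow a point $(\xi,v)$.
Its first coordinate at each cut is given by the first item.
If its second coordinate meets $N$ during a piece, then, since $\rho<y-1$, the
whole piece lies in an excursion.
If it does not meet $N$, it is not moved by any letter of rank less than $j$,
and the piece acts on the point as recorded in the first item.
We can therefore proceed from cut to cut.
If the class of $\xi$, the current cut and the current position begin a record
of the second item, we pass to the end of that record.
Otherwise, we apply the permutation recorded for the next piece.
This yields the image of $(\xi,v)$, and proves the claim.

By Lemma~\ref{le:local}, the first item takes at most $\exp(Cnx^{-1/7})$ values.
By Lemma~\ref{le:exc}, the second consists of at most $2^{15}n/x$ records.
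Each record takes at most $32x(n+1)^2(7t)^2<n^5$ values, so the second item
takes at most $\exp(Cn(\log x)/x)$ values.
Since $x>n^{1/250}$, positive words of length $n$ give at most
$\exp(Cn^\beta)$ elements.
Summation over lengths gives the bound on $\gamma_S$.

By Lemma~\ref{le:Ore}, $\Gamma$ is the group of fractions of $S$.
By Lemma~\ref{le:tree}, $\gamma_\Gamma(Rn)\ge2^n$.
\QED

\section{FURTHER RESULTS}
\subsection{TWO GENERATORS}
The number of generators may be brought down to the least possible.
\begin{corollary}
\label{co:two}
There is a cancellative semigroup on two generators, of growth at most
$\exp(Cn^\beta)$, whose group of fractions has exponential growth.
\end{corollary}
\proof
In $\Gamma^5\rtimes\mathbb Z/5\mathbb Z$, take the cyclic shift of the
coordinates and the element $(a,b,c,d,f)$.
Positive words of length at most $n$ in these two give at most
$5\gamma_S(n)^5$ elements.
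By Lemma~\ref{le:Ore}, the group they generate is the group of fractions.
It contains the five shifts of $(a,b,c,d,f)$.
These generate a subgroup that projects onto $\Gamma$, so the growth is
exponential.
\QED

\subsection{INVARIANT GENERALIZED QUALITATIVE PROBABILITIES}
Two subsets of a group are {\em equidecomposable} if one can be cut into
finitely many pieces whose right translates, suitably chosen, partition the
other.
A set is {\em paradoxical} if it is equidecomposable with each of two disjoint
subsets of itself.
A group of subexponential growth has no non-empty paradoxical subset~\cite{Ro}.
It therefore carries an invariant conditional probability that allows
conditioning on every non-empty event~\cite{Ar}, \cite[Theorem 1]{Pr}.
Even the qualitative form of this fails for $\Gamma$.

The generalized qualitative probabilities of~\cite{Le} are pre-orders on events.
We need only two of their properties.
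First, $E\subseteq E'$ implies $E\le E'$.
Second, if $E$ and $E'$ are disjoint, $E\le E'$ and $E\cup E'\le E$, then $E'$
is {\em null}, i.e., $E'\le\emptyset$.
Call such a pre-order {\em invariant} if equidecomposable events are equivalent.
\begin{corollary}
\label{co:gqp}
$\Gamma$ has a non-empty paradoxical subset.
Every invariant generalized qualitative probability on the subsets of $\Gamma$
has a non-empty null event.
\end{corollary}
\proof
Let $E$ be the set of all elements $g_\epsilon$ of Lemma~\ref{le:tree}, and let
$E_i$ be the set of those for which $\epsilon$ ends in $i$.
The map $g_\epsilon\mapsto g_{\epsilon i}$ is a bijection from $E$ onto $E_i$
that uses finitely many right translations.
So $E$ is paradoxical.
Invariance gives $E_0\cup E_1\le E\le E_0\le E_1$, and $E_1$ is null.
\QED
Two questions remain.
We do not know whether the group of fractions of a semigroup of subexponential
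growth can contain a free semigroup on two generators.
We have also made no effort to reduce $\beta$, and do not know how small it can
be.

\end{document}
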